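\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\E}{\mathbf{E}}

\begin{document}

\title{The difference between the numbers of $a$-values and $b$-values of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Landau, the numbers of solutions of $\zeta(s)=a$ and of $\zeta(s)=b$ up to height $t$ differ by $O(\log t)$. For distinct $a,b\neq0,1$ we prove that the typical size of this difference is $(\log\log t)^{1/4}$. We determine its limiting distribution, which is not Gaussian, and all its moments. The limit is a normal law whose variance is an explicit multiple of a Brownian local time. The same local time counts the $a$-values in a sector with vertex $1/2+it$. All results are unconditional.
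\end{abstract}

\section{Introduction}

The zeros of the Riemann zeta function are counted by the Riemann--von Mangoldt formula. Selberg \cite{Se1} showed that the error term of this formula is normally distributed, with typical size $\sqrt{\log\log t}$ at height $t$. In this paper we ask how evenly $\zeta(s)$ takes its other values.

For a complex number $a\neq0$, the roots $\rho_a=\beta_a+i\gamma_a$ of $\zeta(s)=a$ are known as the $a$-values. Let $N_a(t)$ count those with $\beta_a>0$ and $0<\gamma_a\le t$, with multiplicity, and define $S_a(t)$ by
\[
N_a(t)=\frac{t}{2\pi}\log\frac{t}{2\pi e\,m_a}+S_a(t),
\]
where $m_1=2$ and $m_a=1$ for $a\ne1$. In 1913 Landau \cite{BLL} proved that $S_a(t)=O(\log t)$. In particular $N_a(t)-N_b(t)=O(\log t)$ for $a,b\neq1$. We know of no published improvement of this bound, even on average over $t$.

More is known about the real parts. Selberg \cite{Se2} (see also \cite{Ts}) proved on the Riemann hypothesis that at least half of the $a$-values are to the left of the critical line, and he predicted that the true proportion is $3/4$. Borchsenius and Jessen \cite{BJ} counted the $a$-values in fixed strips to the right of the line, and Lamzouri, Lester and Radziwi\l\l\ \cite{LLR} supplied an error term. Ha and Lee \cite{HL} moved towards the line and showed that
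\begin{equation}\label{eq:HL}
\#\Big\{\rho_a:\ \beta_a>\tfrac12+(\log T)^{-\theta},\ T<\gamma_a<2T\Big\}\sim\frac{T(\log T)^\theta}{8\pi^{3/2}\sqrt{\theta\log\log T}}
\end{equation}
for $0<\theta<1/13$. See \cite{LL} for linear combinations of $L$-functions.

Formula \eqref{eq:HL} is a first moment at one distance from the critical line. To compare $N_a(t)$ with $N_b(t)$ we need the joint distribution at all distances. Throughout the paper $\tau$ is uniformly distributed on $[T,2T]$, and
\[
V:=\log\log T.
\]
We write $\mathcal N$ for a standard normal variable. We write $\ell$ for the local time at $0$, up to time $1$, of a standard Brownian motion independent of $\mathcal N$. Recall that $\ell$ has the same law as $|\mathcal N|$. For $\lambda=(\lambda_1,\lambda_2)\in\mathbf R\times\mathbf Z$ put
\[
\Psi(\lambda):=\frac{\Gamma(1+|\lambda|^2/4)}{|\lambda|^2\,\Gamma(3/2+|\lambda|^2/4)},
\]
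and let $\int\cdots d\lambda$ mean integration over $\lambda_1$ and summation over $\lambda_2$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $a_1,\dots,a_d$ be distinct nonzero complex numbers. Let $c_1,\dots,c_d$ be real numbers, not all zero, with $\sum c_j=0$. Put
\[
\varphi(\lambda):=\sum_jc_je^{i(\lambda_1\log|a_j|+\lambda_2\arg a_j)},\qquad
\kappa:=\frac1{4(2\pi)^{5/2}}\int|\varphi(\lambda)|^2\Psi(\lambda)\,d\lambda .
\]
Then $0<\kappa<\infty$, and as $T\to\infty$
\[
\frac1{(\log\log T)^{1/4}}\sum_jc_jS_{a_j}(\tau)\longrightarrow\sqrt{\kappa\ell}\;\mathcal N
\]
in distribution and with all moments.
\end{thm}

\begin{cor}\label{cor:main}
Let $a,b\neq0,1$ be distinct. Then
\[
\int_T^{2T}\big(N_a(t)-N_b(t)\big)^2dt\sim c(a/b)\,T\sqrt{\log\log T},
\]
where
\[
c(z)=\frac1{8\pi^3}\int\big(1-\cos(\lambda_1\log|z|+\lambda_2\arg z)\big)\Psi(\lambda)\,d\lambda .
\]
If $\psi(T)\to\infty$, then for all $t\in[T,2T]$ outside a set of measure $o(T)$,
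\[
\frac{(\log\log T)^{1/4}}{\psi(T)}\le|N_a(t)-N_b(t)|\le\psi(T)(\log\log T)^{1/4}.
\]
\end{cor}

The random variance has an arithmetic meaning. Fix $0<\alpha<\pi/2$ and $0<\theta\le1$. Let $C_a(t)$ be the number of $a$-values $\frac12+it+z$ with
\[
|\arg z|\le\alpha,\qquad |z|\ge(\log T)^{-\theta}.
\]

\begin{thm}\label{thm:sector}
For every $a\neq0$,
\[
\frac{C_a(\tau)}{\sqrt{\theta\log\log T}}\longrightarrow\frac{\tan\alpha}{2\sqrt2\,\pi}\;\ell
\]
in distribution and with all moments. For $\theta=1$ this holds jointly with Theorem \ref{thm:main}, with the same variable $\ell$.
\end{thm}

The mean of the limit is $\tan\alpha/(2\pi^{3/2})$, which is the value suggested by summing \eqref{eq:HL} over the scales in the sector. Our results do not decide on which side of the critical line the $a$-values very close to it lie, so they leave Selberg's prediction open.

The proofs have two major steps. By the argument principle, $S_a(t)$ is essentially the winding number of the curve $\sigma\mapsto\zeta(\sigma+it)$ about $a$. In the first step we replace this curve by a random one. Let $Z(v)$, $v\in\mathbf R$, be a complex Brownian motion with $Z(0)=0$ and $\E|Z(v)|^2=|v|$. Put $K(x)=e^{x-e^x}$ and, for $|\Im w|<\pi/2$,
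\begin{equation}\label{eq:G}
G(w):=\int_{\mathbf R}K(v-w)Z(v)\,dv=\int_{\mathbf R}\big(\exp(-e^{v-w})-\mathbf 1_{v<0}\big)\,dZ(v).
\end{equation}
This is a Gaussian analytic function with stationary increments.

\begin{thm}\label{thm:coupling}
Fix $0<\alpha<\pi/2$ and $A,B\ge1$. Let $M\ge3$, $r>0$ and $U$ satisfy
\[
r\le M^{-30B},\qquad 30B\log M\le U\le M,\qquad re^{-U}\ge M^{30B}/\log T .
\]
Then $\tau$, $Z$ and a complex random variable $\Xi$ can be defined on one probability space so that the following holds with probability $1-O(M^{-A})$. On the rectangle $30B\log M\le\Re w\le U$, $|\Im w|\le\alpha$, the function $\log\zeta(\frac12+re^{-w}+i\tau)$ is analytic, and
\[
\log\zeta(\tfrac12+re^{-w}+i\tau)=\Xi+G(w)+O(M^{-B}).
\]
If $r\ge e^{-M}$, then $\Xi$ is independent of $Z$ and $\E|\Xi|^2\ll\log(1/r)$. The implied constants depend only on $\alpha$, $A$ and $B$.
\end{thm}

The closest earlier result is due to Vassaux \cite{Va}, who built on Bourgade \cite{Bo}. He proved that $V^{-1/2}\log\zeta(\frac12+(\log T)^{-\theta}+i\tau)$ converges to Brownian motion as a process in $\theta$, and he deduced the weak convergence of its occupation measure. That describes $\log\zeta$ to within $o(\sqrt V)$, whereas a winding number requires precision $o(1)$. Gaussian approximations of the random Euler product were developed by Saksman and Webb \cite{SW}.

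The second step is a limit theorem for the windings of $e^{\Xi+G}$, which is Proposition \ref{prop:model} below. Planar Brownian motion makes many small turns near each point, so its windings about two points differ by as much as the windings themselves \cite{PY}. Our curve is smooth. It visits the neighborhood of $a$ and $b$ about $\sqrt V$ times, and each visit changes the difference of the windings by a centered amount of bounded variance. This explains the exponent $1/4$. Limit laws of these shapes for additive functionals of Markov processes go back to Darling and Kac \cite{DK}, Dobrushin \cite{Do}, and Kasahara and Kotani \cite{KK}. For windings of stationary Gaussian processes see \cite{BF}.

Section \ref{sec:coupling} contains the proof of Theorem \ref{thm:coupling}, and Section \ref{sec:model} treats the random model. In Section \ref{sec:aval} we prove Theorems \ref{thm:main} and \ref{thm:sector} and Corollary \ref{cor:main}. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable and $dA$ for area measure. We fix $\alpha'$ with $\alpha<\alpha'<\pi/2$.

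\section{The Brownian approximation near the critical line}\label{sec:coupling}

For $Y\ge3$ define
\[
R_Y(s):=\sum_{2\le n\le Y^2}\frac{\Lambda(n)}{n^s\log n}\min\Big(1,\frac{\log(Y^2/n)}{\log Y}\Big).
\]
Let the $X(p)$ be independent and uniform on the unit circle, and put $X(p^j)=X(p)^j$. We need two lemmas, whose proofs are given in Section \ref{sec:lemmas}.

\begin{lem}\label{lem:approx}
Let $3\le Y\le T^{1/100}$ and $0<r\le1$. With probability $1-O(Y^{-r/4}\log T/\log Y)$ we have $\zeta(\frac12+z+i\tau)\neq0$ and
\[
\log\zeta(\tfrac12+z+i\tau)=R_Y(\tfrac12+z+i\tau)+O(Y^{-r/4})
\]
for all $z$ with $|\arg z|\le\alpha$ and $\Re z\ge r$.
\end{lem}

In the next lemma $|\cdot|$ and $|\cdot|_1$ are the Euclidean and $\ell^1$ norms, and $C$ is a large absolute constant.

\begin{lem}\label{lem:transfer}
Let $k\ge2$ be even, $Y\ge3$ and $Y^{12k}\le T$. For prime powers $n\le Y^2$ let $\mathbf b_n\in\mathbf C^D$ satisfy $|\mathbf b_n|_1\le1$. Put
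\[
P(t)=\sum_n\mathbf b_nn^{-it},\qquad P(X)=\sum_n\mathbf b_nX(n),\qquad \Sigma^2=\sum_p\Big(\sum_j|\mathbf b_{p^j}|\Big)^2 .
\]
\begin{enumerate}
\item We have $\E|P(\tau)|^k\le(C\Sigma\sqrt k)^k+O(T^{-1/2})$.
\item Let $F:\mathbf C^D=\mathbf R^{2D}\to[0,1]$ be continuous, with Fourier transform supported in $[-R,R]^{2D}$. If $1\le R\le Y/(2D)$ and $k\ge C^3R^2D\Sigma^2$, then
\[
\E F(P(\tau))=\E F(P(X))+O(2^{-k}+T^{-1/2}).
\]
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
We may assume that $M$ is large. Note that $M\le\log T$. Call an event \emph{likely} if its probability is $1-O_A(M^{-A})$ for every $A$. Let $\mathcal R$ be the rectangle in the theorem, and let $\mathcal R'$ be the larger rectangle $30B\log M-1\le\Re w\le U+1$, $|\Im w|\le\alpha'$.

Define $Y$ by $\log Y=M^{1-30B}\log T$, so that $\log Y\ge Me^U/r$. Apply Lemma \ref{lem:approx} with $re^{-U}\cos\alpha$ in place of $r$. It is then likely that $\log\zeta$ is analytic and equal to $R_Y+O(M^{-B})$ at all the points in question. So it is enough to approximate $R_Y$.

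We first group the primes. Put $v_n=\log(r\log n)$, so that $n^{-z}=\exp(-e^{v_n-w})$ for $z=re^{-w}$. Let
\[
y=e^{1/r},\qquad\delta=M^{-B-2},\qquad D=\lfloor(U+\log M)/\delta\rfloor\le2M^{B+3},
\]
and define, for $1\le m\le D$,
\[
P_0(t)=\sum_{2\le n\le y}\frac{\Lambda(n)}{n^{1/2+it}\log n},\qquad
P_m(t)=\sum_{(m-1)\delta<v_p\le m\delta}\frac1{p^{1/2+it}} .
\]
All the integers in these sums are at most $Y$. Write
\[
\mathcal E(w):=R_Y(\tfrac12+re^{-w}+i\tau)-P_0(\tau)-\sum_{m=1}^D\exp(-e^{m\delta-w})P_m(\tau)=\sum_n\frac{e_n(w)}{n^{1/2+i\tau}} .
\]
For $w\in\mathcal R'$ we have
\[
e_n(w)\ll\begin{cases}
e^{-\Re w}\,r\log n&\text{if }n\le y,\\
\delta&\text{if $n$ is prime and }0<v_n\le D\delta,\\
\exp(-e^{v_n-U-1}\cos\alpha')&\text{if $n$ is prime and }v_n>D\delta,\\
1&\text{if $n>y$ is a higher prime power.}
\end{cases}
\]
By Mertens' estimates, the quantity $\Sigma^2$ attached to $\mathcal E(w)$ is
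\[
\ll M^{-60B}+\delta^2M+e^{-cM}+y^{-1/3}\ll M^{-2B-3}
\]
for some $c>0$. For fixed even $k$, subharmonicity and Lemma \ref{lem:transfer}(1) give
\begin{equation}\label{eq:max}
\E\max_{\mathcal R}|\mathcal E|^k\ll\iint_{\mathcal R'}\E|\mathcal E|^k\,dA\ll_kM^{1-(B+3/2)k}.
\end{equation}
Hence it is likely that $|\mathcal E|\le M^{-B}$ on $\mathcal R$.

Next we couple the sums $P_m$ with Gaussian variables. Let $P=(P_1,\dots,P_D)$, and add the coordinate $P_0$ if $r\ge e^{-M}$. In both cases $\Sigma^2\ll M$ for this vector. Fix a Schwartz probability density $\phi$ on $\mathbf R$ whose Fourier transform is supported in $[-1,1]$, and put $R=M^{2B+4}$. Let $\eta$ be a random vector, independent of everything else, whose real coordinates are independent with density $R\phi(Rx)$. It is likely that $|\eta|_1\ll DM/R\ll M^{-B}$.

For a Borel set $\mathcal B$, the function $F(x)=\mathbf P[x+\eta\in\mathcal B]$ satisfies the hypotheses of Lemma \ref{lem:transfer}(2) with an even $k\asymp M^{18B}$. By Bernstein's inequality its third partial derivatives are at most $R^3$. Now replace the $X(p)$ with $p>y$, one at a time, by independent standard complex Gaussians. The first two moments agree, so by Taylor's formula $\E F(P(X))$ changes in total by
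\[
\ll R^3\sum_{p>y}p^{-3/2}\ll e^{-M}.
\]
The vector $P(X)$ has become a vector $P^*$ with coordinates $s_mg_m$, $1\le m\le D$, and possibly $P_0(X)$. Here the $g_m$ are independent standard complex Gaussians, independent of $P_0(X)$, and
\[
s_m^2=\sum_{(m-1)\delta<v_p\le m\delta}\frac1p=\delta+O(r).
\]
These bounds are uniform in $\mathcal B$. Thus the laws of $P(\tau)+\eta$ and $P^*+\eta$ are within $O_A(M^{-A})$ in total variation. Take a maximal coupling of the two sums, and then sample the summands from their conditional laws. In this way $\tau$ and $P^*$ are defined on one space, and it is likely that $|P(\tau)-P^*|_1\ll M^{-B}$.

We can write $\sqrt\delta\,g_m=Z_m:=Z(m\delta)-Z((m-1)\delta)$ with a Brownian motion $Z$ independent of $P_0(X)$. Since $s_m=\sqrt\delta+O(\sqrt r)$, it is likely that $\sum_{m\ge1}|P_m(\tau)-Z_m|\ll M^{-B}$. Put $\Xi=P_0(X)$ if $r\ge e^{-M}$, and $\Xi=P_0(\tau)$ otherwise. In the first case $\E|\Xi|^2\ll\log\log y=\log(1/r)$.

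Finally, by \eqref{eq:G} and the It\^o isometry,
\[
G(w)-\sum_{m=1}^D\exp(-e^{m\delta-w})Z_m
\]
is a centered Gaussian analytic function with variance $\ll M^{-60B}+\delta^2M+e^{-cM}$ on $\mathcal R'$. As in \eqref{eq:max}, it is likely to be at most $M^{-B}$ on $\mathcal R$. Since $|\exp(-e^{m\delta-w})|\le1$, the theorem follows.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:approx} and \ref{lem:transfer}}\label{sec:lemmas}

Let $\rho=\beta+i\gamma$ denote a nontrivial zero of $\zeta$. Selberg's density theorem \cite[Theorem 9.19(C)]{Ti} states that $N(\sigma,T)\ll T^{1-(\sigma-1/2)/4}\log T$ uniformly for $\sigma\ge1/2$. By partial summation, for $x\ge0$ and $Y\le T^{1/100}$,
\begin{equation}\label{eq:density}
\sum_{\substack{|\gamma|\le4T\\ \beta\ge1/2+x}}(\beta-\tfrac12)\ll T^{1-x/5},\qquad
\sum_{|\gamma|\le4T}Y^{2|\beta-1/2|}\ll T\log T .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
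Put $k(z)=(Y^{2z}-Y^z)/(z^2\log Y)$. Selberg's formula \cite[Theorem 14.20]{Ti} reads
\[
E(s):=R_Y'(s)-\frac{\zeta'}{\zeta}(s)=\sum_\rho k(\rho-s)+\sum_{j\ge1}k(-2j-s)-k(1-s).
\]
After rescaling $z$ by $\log Y$ we see that, for every real $x$,
\[
\iint_{\Re z\le x}|k|\,dA\ll\frac{Y^x+Y^{2x}}{\log Y}.
\]
For $\sigma\ge1/2$ and $T/2\le t\le3T$, the pole, the trivial zeros and the zeros with $|\gamma|>4T$ contribute $O(Y\log T/T)$ to $E(s)$. Let $\mathcal S$ be the region $|\arg z|\le\alpha'$, $r/2\le\Re z\le4$. By Fubini's theorem and \eqref{eq:density},
\begin{align*}
\E\iint_{\mathcal S}|E(\tfrac12+z+i\tau)|\frac{dA(z)}{|z|}
&\ll\frac1T\int_{T/2}^{3T}\int_{1/2+r/2}^{9/2}|E(\sigma+it)|\,d\sigma\,dt\\
&\ll Y^{-r/2}\frac{\log T}{\log Y}.
\end{align*}
Also by \eqref{eq:density}, $\frac12+i\tau+\mathcal S$ contains a zero with probability $O(T^{-r/10})$. So, with the stated probability, it contains no zero and the integral over $\mathcal S$ is at most $Y^{-r/4}$.

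Suppose this happens. Every $z$ with $|\arg z|\le\alpha$ and $r\le\Re z\le3$ is the center of a disc of radius $\gg|z|$ inside $\mathcal S$. By the sub-mean value inequality on these discs, the integral of $|E|$ along the horizontal segment from $z$ to the line $\Re z=3$ is $O(Y^{-r/4})$. For $\Re z\ge3$ we trivially have $\log\zeta-R_Y\ll Y^{-1}$. This proves the lemma.
\end{proof}

The idea of passing from moments to distributions through band-limited test functions is taken from Diakonikolas, Kane and Nelson \cite{DKN}.

\begin{proof}[Proof of Lemma \ref{lem:transfer}]
A product of at most $k$ factors $n^{\pm i\tau}$ has the form $(m/m')^{i\tau}$ with $m,m'\le Y^{2k}$. Its mean differs by $O(Y^{2k}/T)$ from the mean of the corresponding product of the $X(n)^{\mp1}$. The absolute values of the coefficients of all the real coordinates of $P$ add up to at most $2Y^2$. Hence
\[
\E|P(\tau)|^k=\E|P(X)|^k+O(Y^{5k}/T).
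\]
The vector $P(X)$ is a sum of independent centered vectors, one for each prime. So $\E|P(X)|^k\le(C\Sigma\sqrt k)^k$ by symmetrization and Khintchine's inequality. This gives (1).

By Bernstein's inequality, all partial derivatives of $F$ of order $j$ are at most $R^j$. Let $F_k$ be the Taylor polynomial of $F$ at $0$ of degree $k-1$. Then
\[
\E F_k(P(\tau))-\E F_k(P(X))\ll\frac{Y^{5k}}T,\qquad |F(x)-F_k(x)|\le\frac{(R\sqrt{2D}\,|x|)^k}{k!}.
\]
By the moment bounds just proved and Stirling's formula, the last expression has mean $O(2^{-k}+Y^{6k}/T)$ both at $x=P(\tau)$ and at $x=P(X)$. This gives (2).
\end{proof}

\section{Estimates on the random model}\label{sec:model}

From now on $a_j$, $c_j$, $\alpha$ and $\theta$ are fixed, and implied constants may depend on them. As some $c_j$ may vanish, we can assume that the number $a$ of Theorem \ref{thm:sector} is one of the $a_j$.

Let $I$ be a real interval and let $f$ be analytic on $I\times[-\alpha,\alpha]\subset\mathbf C$. Define
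\begin{align*}
Q(f;I)&:=\sum_jc_j\cdot\big(\text{increment of $\arg(e^{f(u)}-a_j)$ along $I$}\big),\\
C(f;I)&:=\text{number of zeros of $e^f-a$ in $I\times[-\alpha,\alpha]$}.
\end{align*}
An increment is taken to be $0$ if the function vanishes on $I$. Put
\[
h=\lfloor V^{1/1000}\rfloor,\qquad H=h^{10},\qquad n(\theta)=\lfloor\theta V/H\rfloor-1,\qquad n=n(1).
\]

\begin{prop}\label{prop:model}
Fix $B>4$. Let $\Xi$ be independent of $Z$, with $\Xi/\sqrt V\to0$ in probability. Let $f$ be a random function which, with probability $1-O(V^{-B})$, is analytic and equal to $\Xi+G+O(V^{-B})$ on $[H,nH]\times[-\alpha,\alpha]$. Then, on an extension of the probability space, there are random variables $Q^*$ and $C^*$ with the following properties.
\begin{enumerate}
\item With probability $1-O(V^{2-B/2})$,
\[
Q(f;[H,nH])=Q^*+O(1),\qquad C(f;[H,n(\theta)H])=C^* .
\]
\item $\|Q^*\|_p\ll_pV^{1/4}$ and $\|C^*\|_p\ll_pV^{1/2}$ for every $p\ge2$.
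\item In distribution, and jointly if $\theta=1$,
\[
\frac{Q^*}{2\pi V^{1/4}}\to\sqrt{\kappa\ell}\,\mathcal N,\qquad\frac{C^*}{\sqrt{\theta V}}\to\frac{\tan\alpha}{2\sqrt2\,\pi}\,\ell .
\]
\end{enumerate}
\end{prop}

We prepare for the proof with three lemmas. We shall often use the following consequence of Jensen's formula (see \cite[\S9.4]{Ti}). Let $F$ be analytic on $|z-z_0|\le R$ and let $0<\epsilon<1$. Consider the number of zeros of $F$ in $|z-z_0|\le(1-\epsilon)R$, and the increment of $\arg F$ along any zero-free segment of the horizontal diameter of this smaller disc. Both are
\begin{equation}\label{eq:jensen}
\ll\epsilon^{-1}\big(1+\log\max|F/F(z_0)|\big).
\end{equation}

\begin{lem}\label{lem:box}
Let $f$ be analytic on $[-2,2]\times[-\alpha',\alpha']$, with $|f-f(0)|\le M$ there. Let $0<\eta\le1$, and suppose that $\max_{0\le u\le1}|f(u)-f(0)|\ge\eta$. Then for each $j$ there is a $u_j\in[0,1]$ with
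\begin{equation}\label{eq:lower}
|e^{f(u_j)}-a_j|\gg\eta\max(1,|e^{f(0)}|).
\end{equation}
For every interval $I\subset[0,1]$, each term of $Q(f;I)$, and also $C(f;I)$, is $O(1+M+\log(1/\eta))$.
\end{lem}

\begin{proof}
If $|e^{f(0)}|\le|a_j|/2$, take $u_j=0$. Otherwise choose $u$ with $|f(u)-f(0)|=\eta$. Then $|e^{f(u)}-e^{f(0)}|\gg\eta|e^{f(0)}|$, so \eqref{eq:lower} holds at $0$ or at $u$. On the whole rectangle $e^f-a_j\ll e^M\max(1,|e^{f(0)}|)$. Map the rectangle conformally onto a disc, preserving the real axis and sending $u_j$ to the center, and apply \eqref{eq:jensen}.
\end{proof}

We cut $[H,nH]$ into \emph{long blocks} $[mH,(m+1)H-3h]$ and \emph{short blocks} $[(m+1)H-3h,(m+1)H]$, where $1\le m<n$. The two families are treated separately in the same way. So fix one of them and write its blocks as $[t_m,t_m+J]$, where $J=H-3h$ or $J=3h$.

For a continuous path $\omega:[-h,J+h]\to\mathbf C$, extended by constants to $\mathbf R$, put
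\[
G_\omega(w)=\int_{\mathbf R}K(v-w)\omega(v)\,dv .
\]
For $|\Im w|\le\alpha'$ we have
\begin{equation}\label{eq:K}
\int_{\mathbf R}K(v-w)\,dv=1,\qquad K(v-w)\ll e^{-|v-\Re w|}.
\end{equation}
Define three functionals, each invariant under $\omega\mapsto\omega+2\pi i$:
\[
q(\omega)=Q(G_\omega;[0,J]),\qquad\nu(\omega)=C(G_\omega;[0,J]),\qquad L(\omega)=\int_0^J\mathbf 1_{[0,1]}(\Re\omega(v))\,dv .
\]
Let $\E_x$ denote expectation when $\omega$ has the increments of $Z$, $\Re\omega(-h)=x$, and $\Im\omega(-h)$ is independent and uniform on $[0,2\pi]$. Call a $2\pi i$-periodic functional $g$ \emph{admissible} if
\[
(\E_x|g|^p)^{1/p}\ll_pH^2e^{-|x|/H}\qquad\text{for all $x\in\mathbf R$ and $p\ge1$}.
\]
In this case put $\langle g\rangle=\int_{\mathbf R}\E_xg\,dx$.

\begin{lem}\label{lem:block}
The functionals $q^2$, $\nu$ and $L$ are admissible, and $\E_x[q\mid\Re\omega]=0$. We have $0<\kappa<\infty$, and as $T\to\infty$,
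\[
\langle L\rangle=J,\qquad\langle\nu\rangle\sim\frac{\tan\alpha}{4\pi}J,\qquad\langle q^2\rangle\sim2\sqrt2\,\pi^2\kappa J .
\]
\end{lem}

\begin{proof}
Integration by parts gives
\begin{equation}\label{eq:derivative}
G_\omega'(w)=\int_{-h}^{J+h}K(v-w)\,d\omega(v).
\end{equation}
Let $0\le k<J$ be an integer. The maximum of $|G_\omega'|$ on $[k-2,k+2]\times[-\alpha',\alpha']$ has bounded moments of every order, by subharmonicity. The increment $G_\omega(k+1)-G_\omega(k)$ is a complex Gaussian with variance $\gg1$. By Lemma \ref{lem:box}, the $L^p$ norms of $\nu$ and of each term of $q$ are therefore $O_p(H)$, uniformly in $x$.

Let $|x|$ be large. By \eqref{eq:K}, outside an event of probability $O(e^{-cx^2/H})$, both $\Re\omega$ and $\Re G_\omega$ stay within $|x|/2$ of $x$. Then $\nu=L=0$, and $q\ll e^{-|x|/2}$ because $\sum c_j=0$. By the Cauchy--Schwarz inequality the $L^p$ norms of $q$, $\nu$ and $L$ are $O_p(He^{-|x|/H})$. This proves admissibility.

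The map $\omega\mapsto\overline\omega+2i\arg a_j$ preserves $\Re\omega$ and the law of $\omega$ modulo $2\pi i$. It changes the sign of the $j$th term of $q$. Hence $\E_x[q\mid\Re\omega]=0$.

To compute the means, let $\mathcal C=\mathbf C/2\pi i\mathbf Z$ and let $\omega$ start from $\omega(-h)=0$. Then
\[
\langle g\rangle=\frac1{2\pi}\,\E\iint_{\mathcal C}g(\omega+z)\,dA(z).
\]
This gives $\langle L\rangle=J$ at once. By the area formula, $\iint_{\mathcal C}\nu(\omega+z)\,dA(z)$ is the integral of $|G_\omega'|^2$ over $[0,J]\times[-\alpha,\alpha]$. There, by \eqref{eq:derivative},
\[
\E|G_\omega'(w)|^2=\int_{\mathbf R}e^{2v}\exp(-2e^v\cos\Im w)\,dv+O(e^{-h})=\frac1{4\cos^2\Im w}+O(e^{-h}).
\]
The formula for $\langle\nu\rangle$ follows.

For $q$ we use the Fourier transform on $\mathcal C$, with kernel $e^{-i(\lambda_1\Re z+\lambda_2\Im z)}$. Let $\Phi(z)=\sum_jc_j\log|e^z-a_j|$. Its gradient $(\Phi_1,\Phi_2)$ is integrable on $\mathcal C$ because $\sum c_j=0$, and its Laplacian is $2\pi\sum_jc_j\delta_{\log a_j}$. So the Fourier transform of the gradient is $-2\pi i\,\overline{\varphi(\lambda)}\,\lambda/|\lambda|^2$. Write $G_\omega(u)=x(u)+iy(u)$ for real $u$. By the Cauchy--Riemann equations, for almost all $z$,
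\[
q(\omega+z)=\int_0^J\big(\Phi_1(z+G_\omega(u))\,y'(u)-\Phi_2(z+G_\omega(u))\,x'(u)\big)\,du .
\]
This is an integrable function of $z$, and its Fourier transform has modulus
\[
\frac{2\pi|\varphi(\lambda)|}{|\lambda|}\left|\int_0^J\frac{\lambda_1y'(u)-\lambda_2x'(u)}{|\lambda|}\,e^{i(\lambda_1x(u)+\lambda_2y(u))}\,du\right| .
\]
The processes $(\lambda_1y-\lambda_2x)/|\lambda|$ and $(\lambda_1x+\lambda_2y)/|\lambda|$ are independent copies of $x$. Therefore Plancherel's theorem gives
\begin{equation}\label{eq:plancherel}
\langle q^2\rangle=\frac1{2\pi}\int\frac{|\varphi(\lambda)|^2}{|\lambda|^2}\int_0^J\!\!\int_0^J\varrho(u,u')\,e^{-|\lambda|^2b(u,u')/2}\,du\,du'\,d\lambda,
\end{equation}
where
\begin{align*}
\varrho(u,u')&=\E[x'(u)x'(u')]=\frac12\int_{-h}^{J+h}K(v-u)K(v-u')\,dv,\\
b(u,u')&=\E(x(u)-x(u'))^2=\int_u^{u'}\!\!\int_u^{u'}\varrho .
\end{align*}
Extending the integral defining $\varrho$ to $\mathbf R$ increases it by $O(e^{-h})$ and turns it into $\frac18\cosh^{-2}((u-u')/2)$. It follows that
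\[
b(u,u')=\log\cosh\frac{u-u'}2+O(H^2e^{-h}),\qquad b(u,u')\gg\min(1,(u-u')^2).
\]
So $J^{-1}$ times the inner double integral in \eqref{eq:plancherel} is $O(1/(1+|\lambda|))$. For fixed $\lambda$ it tends to
\[
\frac18\int_{\mathbf R}\Big(\cosh\frac u2\Big)^{-2-|\lambda|^2/2}du=\frac{\sqrt\pi}4\,|\lambda|^2\Psi(\lambda).
\]
Since $\varphi(\lambda)\ll\min(1,|\lambda|)$, dominated convergence applies and gives
\[
\frac{\langle q^2\rangle}J\to\frac1{8\sqrt\pi}\int|\varphi|^2\Psi\,d\lambda=2\sqrt2\,\pi^2\kappa<\infty .
\]
Finally $\kappa>0$, because $\varphi$ is continuous and, the $a_j$ being distinct, not identically zero.
\end{proof}

We now add up the blocks. Put $\omega_m(v)=\Xi+Z(t_m+v)$ for $-h\le v\le J+h$. The time intervals $[t_m-h,t_m+J+h]$ are separated from each other, and from $0$, by gaps of length at least $h$. Modulo $2\pi$, the increment of $\Im Z$ over such a gap is within $O(e^{-h/4})$ of the uniform law in total variation. Hence, on an extension of the space, there are paths $\tilde\omega_m$ with the following properties.
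\begin{itemize}
\item $\Re\tilde\omega_m=\Re\omega_m$.
\item The $\Im\tilde\omega_m$ are independent Brownian paths with uniform starting points in $[0,2\pi]$, and they are independent of $(\Xi,\Re Z)$.
\item With probability $1-O(Ve^{-h/4})$, we have $\tilde\omega_m\equiv\omega_m\pmod{2\pi i}$ for all $m$.
\end{itemize}
For a functional $g$ write $g_m=g(\tilde\omega_m)$.

\begin{lem}\label{lem:sum}
Let $g$ be admissible, and let the sums run over $1\le m<n'$, where $n'\le n$.
\begin{enumerate}
\item If $g\ge0$ and $p\ge1$, then $\big\|\sum g_m\big\|_p\ll_p\langle g\rangle\sqrt V/H+H^3$.
\item If $\langle g\rangle\ll J$, then $\big\|\sum g_m-J^{-1}\langle g\rangle\sum L_m\big\|_2=o(\sqrt V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal F_m$ be generated by $\Xi$ and $\tilde\omega_1,\dots,\tilde\omega_m$. For $0\le m<m'$ the Markov property gives
\begin{equation}\label{eq:markov}
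\E[g_{m'}\mid\mathcal F_m]=\int_{\mathbf R}\pi_{m,m'}(x)\,\E_xg\,dx,
\end{equation}
where $\pi_{m,m'}$ is a normal density with a random mean and with variance at least $(1+(m'-m-1)H)/2$. Applying this to $|g|^k$ with $m=0$, we get
\begin{equation}\label{eq:single}
\E|g_m|^k\ll_kH^{2k+1}m^{-1/2}\qquad(k\ge1).
\end{equation}

(1) By \eqref{eq:markov}, $\E[\sum_{m'>m}g_{m'}\mid\mathcal F_m]\ll\langle g\rangle\sqrt V/H$. We conclude by Garsia's argument \cite{Ga}. We may assume $p>1$. Let $\Sigma_m=g_1+\dots+g_m$, let $\Sigma$ be the full sum, and let $g^*=\max g_m$. Then
\[
\Sigma^p\le p\sum_mg_m\Sigma_m^{p-1}=p\sum_m(\Sigma_m^{p-1}-\Sigma_{m-1}^{p-1})\sum_{m'\ge m}g_{m'} .
\]
Conditioning the $m$th term on $\mathcal F_m$ gives $\E\Sigma^p\ll_p\E[\Sigma^{p-1}(g^*+\langle g\rangle\sqrt V/H)]$. By \eqref{eq:single} with a large $k$ we have $\|g^*\|_p\ll H^3$. H\"older's inequality completes the proof.

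(2) Replacing $g$ by $g-J^{-1}\langle g\rangle L$, we may assume that $\langle g\rangle=0$. Then $\pi_{m,m'}(x)$ can be replaced in \eqref{eq:markov} by $\pi_{m,m'}(x)-\pi_{m,m'}(0)$, which is $O(|x|/(m'-m))$. So $\E[g_{m'}\mid\mathcal F_m]\ll H^4/(m'-m)$. Together with \eqref{eq:single} this gives
\[
\E\Big(\sum g_m\Big)^2\ll H^7\sqrt V\log V=o(V).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Let $Q^*$ be the sum of the $q_m$ over $1\le m<n$ and over both families. Let $C^*$ be the corresponding sum of the $\nu_m$ over $1\le m<n(\theta)$.

(1) Outside an event of probability $O(V^{-B})$ we have $|Z(v)|\le V+|v|$ for all $v$. On this event \eqref{eq:K} gives
\[
G_{\omega_m}(w)=\Xi+G(t_m+w)+O(Ve^{-h})\qquad\text{on }[0,J]\times[-\alpha,\alpha],
\]
and, with Cauchy's estimate, $G'\ll V$ on $[H,nH]\times[-\alpha,\alpha]$.

Let $\mathcal G$ be the union of all blocks $I$ and of the boundaries of the rectangles $I\times[-\alpha,\alpha]$. It has length $O(V)$. Put $\eta=V^{-B/2}$ and $\Omega=\bigcup_j(\log a_j+2\pi i\mathbf Z)$. For $w\in\mathcal G$ the variable $G(w)$ is a rotation invariant Gaussian with variance $\gg1$. So $\Xi+G(w)$ is within $O(\eta)$ of $\Omega$ with probability $O(\eta^2)$. Using a net of mesh $\eta/V$, we see that with probability $1-O(V^2\eta)$ the distance from $\Xi+G$ to $\Omega$ exceeds $\eta$ everywhere on $\mathcal G$.

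When all these events occur, we have
\[
\frac{e^{f(t_m+w)}-a_j}{e^{G_{\omega_m}(w)}-a_j}=1+O(V^{-B/2})
\]
on $[0,J]$ and on the boundary of $[0,J]\times[-\alpha,\alpha]$. On each block the increments of the arguments then agree up to $O(V^{-B/2})$, and the numbers of zeros agree by Rouch\'e's theorem. Summing over the blocks and replacing $\omega_m$ by $\tilde\omega_m$ proves (1).

(2) By Lemma \ref{lem:block} and \eqref{eq:markov}, the $q_m$ of one family are martingale differences. Burkholder's inequality and Lemmas \ref{lem:block} and \ref{lem:sum}(1) give
\begin{equation}\label{eq:moments}
\Big\|\sum q_m\Big\|_p^2\ll\Big\|\sum q_m^2\Big\|_{p/2}\ll\frac{J\sqrt V}H,\qquad
\Big\|\sum(\nu_m+L_m)\Big\|_p\ll\frac{J\sqrt V}H .
\end{equation}

(3) For the short blocks $J/H\to0$, so they are negligible by \eqref{eq:moments}. We consider only the long blocks from now on. Put
\[
\mathcal L_\theta=\int_0^{\theta V}\mathbf 1_{[0,1]}\big(\Re(\Xi+Z(v))\big)\,dv .
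\]
The process $\sqrt2\,\Re Z$ is a standard Brownian motion, and $\Xi/\sqrt V\to0$ in probability. By scaling and the continuity of local time in the space variable, $\mathcal L_\theta/\sqrt{2\theta V}\to\ell$ in distribution. By \eqref{eq:moments} for the short blocks, $\sum_{m<n(\theta)}L_m=\mathcal L_\theta+o(\sqrt V)$ in probability.

The functional $g=\E_x[q^2\mid\Re\omega]$ is admissible, with $\langle g\rangle=\langle q^2\rangle$. Lemmas \ref{lem:block} and \ref{lem:sum}(2) now give, in probability,
\begin{equation}\label{eq:lln}
C^*=\frac{\tan\alpha}{4\pi}\mathcal L_\theta+o(\sqrt V),\qquad\sum_{m<n}g_m=2\sqrt2\,\pi^2\kappa\,\mathcal L_1+o(\sqrt V).
\end{equation}
The first formula gives the limit of $C^*$.

Given $(\Xi,\Re Z)$, the $q_m$ are independent and centered, with variances $g_m$. By \eqref{eq:single}, $\sum\E|q_m|^3\ll H^4\sqrt V=o(V^{3/4})$. Lyapunov's estimate for characteristic functions shows that, for each real $u$,
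\[
\E\Big[\exp\Big(\frac{iu}{2\pi V^{1/4}}\sum q_m\Big)\,\Big|\,\Xi,\Re Z\Big]-\exp\Big(-\frac{u^2}{8\pi^2\sqrt V}\sum g_m\Big)\to0
\]
in $L^1$. By \eqref{eq:lln} the second term can be replaced by $\exp(-\frac12u^2\kappa\,\mathcal L_1/\sqrt{2V})$. Since $\mathcal L_1$ is a function of $(\Xi,\Re Z)$, we conclude that
\[
\Big(\frac{Q^*}{2\pi V^{1/4}},\ \frac{\mathcal L_1}{\sqrt{2V}}\Big)\to\big(\sqrt{\kappa\ell}\,\mathcal N,\ \ell\big)
\]
in distribution. With \eqref{eq:lln} this proves (3).
\end{proof}

\section{The $a$-values of $\zeta(s)$}\label{sec:aval}

Choose $\sigma_0\ge2$ so large that, for $\Re s\ge\sigma_0$, each $\zeta(s)-a_j$ equals its leading term times a factor within $1/2$ of $1$. The leading term is $1-a_j$ if $a_j\neq1$, and $2^{-s}$ if $a_j=1$. For an interval $I\subset[-1,\sigma_0]$ let $W_j(I)$ be the increment of $\arg(\zeta(\sigma+i\tau)-a_j)$ as $\sigma$ runs through $I$ from right to left. It is defined almost surely. Put $W(I)=\sum c_jW_j(I)$.

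By the functional equation, $\zeta(\sigma+it)\to\infty$ as $t\to\infty$, uniformly for $-1\le\sigma\le0$. So this strip contains finitely many $a_j$-values, and by Stirling's formula the continuous argument of $\zeta(-1+it)-a_j$ is $-t\log(t/2\pi e)+O(1)$. On $\Re s=\sigma_0$ the argument is $-t\log m_{a_j}+O(1)$. The argument principle therefore gives
\begin{equation}\label{eq:argument}
2\pi\sum_jc_jS_{a_j}(\tau)=W([-1,\sigma_0])+O(1).
\end{equation}
For an interval $I'\subset(-\infty,V]$ let $D(I')$ be the number of $a$-values $\frac12+i\tau+e^{-w}$ with $\Re w\in I'$ and $|\Im w|\le\alpha$. Thus $C_a(\tau)=D((-\infty,\theta V])$.

Theorem \ref{thm:coupling} does not cover the first scales, the immediate neighborhood of the critical line, or the region to its left. The next lemma handles these ranges, and it also controls the exceptional events.

\begin{lem}\label{lem:crude}
For every $p\ge1$, uniformly in $I$ and $I'$,
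\begin{align*}
\|W(I)\|_p&\ll_pV^{1/20}\big(1+\meas\{u\in[0,V]:\tfrac12+e^{-u}\in I\}\big),\\
\|D(I')\|_p&\ll_pV^{1/20}\big(1+\meas(I'\cap[0,V])\big).
\end{align*}
\end{lem}

\begin{proof}
Let $M\ge V^{1/10000}$ and $\mu=M^{121}$. As before, an event is likely if its probability is $1-O_A(M^{-A})$ for every $A$. We show that it is likely that $W(I)$ and $D(I')$ obey the stated bounds with $\mu^3$ in place of $V^{1/20}$. The lemma then follows by summing over dyadic values of $M$, since $363/10000<1/20$.

By \eqref{eq:jensen} we always have $W(I),D(I')\ll\log T$. So we may assume that $\mu^3\le\log T$. Put
\[
k_0=\lceil\log\mu\rceil,\qquad k_1=\lfloor V-\log\mu\rfloor,\qquad r_0=e^{-k_0}\asymp\frac1\mu,\qquad r_1=e^{-k_1}\asymp\frac\mu{\log T}.
\]
We write $s=\frac12+i\tau+z$ and treat four ranges of $z$.

\medskip
\emph{The range $r_1\le|z|\le r_0$, $|\arg z|\le\alpha$.} Let $f(w)=\log\zeta(\frac12+e^{-w}+i\tau)$. For an integer $k\in[k_0,k_1]$, apply Theorem \ref{thm:coupling} with $\alpha'$ in place of $\alpha$ and with
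\[
B=2,\qquad r=M^{60}e^{2-k},\qquad U=60\log M+4 .
\]
It shows that on $[k-2,k+2]\times[-\alpha',\alpha']$ the function $f$ is likely to be analytic, with increments equal to those of a copy of $G$ up to $O(M^{-2})$.

For each fixed $m$, the vector $(G(u+j/m)-G(u))_{1\le j\le m}$ has a bounded density on $\mathbf C^m$ that does not depend on the real number $u$. This follows from \eqref{eq:G} and the linear independence of distinct exponentials. So all its coordinates are $O(1/M)$ with probability $O_m(M^{-2m})$. As $m$ is arbitrary, it is likely that
\begin{equation}\label{eq:good}
|f-f(k)|\le M\ \text{ on this rectangle},\qquad\max_{0\le u\le1}|f(k+u)-f(k)|\ge1/M .
\end{equation}
There are at most $V\le M^{10000}$ values of $k$, so it is likely that \eqref{eq:good} holds for all of them. We assume this from now on. By Lemma \ref{lem:box}, each interval $[k,k+1]$ contributes $O(M)$ to $W$ and to $D$.

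\medskip
\emph{The range $|z|\ge r_0$, $|\arg z|\le\alpha$.} Only $\Re z\le\sigma_0$ matters. If $C_0\ge\sigma_0$ is a large constant and $c>0$ a small one, this region lies in the disc $|z-C_0|\le C_0-2c/\mu$. By \cite[Theorem 7.2(A)]{Ti},
\[
\int_{T/2}^{3T}|\zeta(\sigma+it)|^2dt\ll T\Big(1+\frac1{\sigma-1/2}\Big)\qquad(\sigma>1/2).
\]
By subharmonicity, the maximum of $|\zeta|^2$ on $|z-C_0|\le C_0-c/\mu$ has mean $O(\mu^3)$. It is therefore likely to be at most $e^M$. By \eqref{eq:jensen} this range contributes $O(\mu M)$.

\medskip
\emph{The range $|z|\le r_1$.} By \eqref{eq:density}, outside an event of probability $O(T^{-r_1/10})=O(e^{-\mu/10})$, every nontrivial zero satisfies
\[
|\beta-\tfrac12|\le\tfrac12\max(r_1,|\gamma-\tau|).
\]
Assume this, and let $s=\frac12+x+i\tau$ with $r_1\le x\le3/2$. Then $|s-\rho|^2\asymp x^2+(\gamma-\tau)^2$. Following Selberg \cite{Se1}, we pair $\rho$ with $\rho'=1-\overline\rho$:
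\[
\Re\Big(\frac1{s-\rho}+\frac1{s-\rho'}\Big)=\frac{2x\big(x^2+(\gamma-\tau)^2-(\beta-\frac12)^2\big)}{|s-\rho|^2|s-\rho'|^2}\asymp\frac x{|s-\rho|^2}.
\]
Thus Riemann's $\xi$-function satisfies
\begin{equation}\label{eq:positive}
\Re\frac{\xi'}{\xi}(s)\asymp x\sum_\rho\frac1{|s-\rho|^2}>0 .
\end{equation}
We also have, for $-1\le\Re s\le2$ and $\Im s\asymp T$,
\begin{equation}\label{eq:stirling}
\frac{\xi'}{\xi}(s)=\frac{\zeta'}{\zeta}(s)+\frac12\log T+O(1).
\end{equation}
By \eqref{eq:good} and Cauchy's estimate, $\zeta'/\zeta(\frac12+x+i\tau)\ll M/x\ll\log T$ for $r_1\le x\le r_0$. For $r_0\le x\le3/2$, the partial fraction formula \cite[Theorem 9.6(A)]{Ti} and the bound $|s-\rho|\gg x$ give $\zeta'/\zeta\ll\mu\log T$. Hence
\begin{equation}\label{eq:logder}
\frac{\xi'}{\xi}(\tfrac12+x+i\tau)\ll\begin{cases}\log T&\text{if }r_1\le x\le r_0,\\ \mu\log T&\text{if }r_0\le x\le3/2.\end{cases}
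\end{equation}

Let $s_1=\frac12+r_1+i\tau$. We use the Hadamard product, the inequality $|(1+v)e^{-v}|\le e^{|v|^2/2}$, and then \eqref{eq:positive} and \eqref{eq:logder}. For $|s-s_1|\le10r_1$ they give
\[
\log\Big|\frac{\xi(s)}{\xi(s_1)}\Big|\le|s-s_1|\Big|\frac{\xi'}{\xi}(s_1)\Big|+\frac{|s-s_1|^2}2\sum_\rho\frac1{|s_1-\rho|^2}\ll r_1\log T\ll\mu .
\]
By \eqref{eq:stirling}, $|\zeta(s)|\le e^{O(\mu)}|\zeta(s_1)|$ on this disc. By \eqref{eq:good} with $k=k_1$ and \eqref{eq:lower}, for each $j$ there is a point $s_2=\frac12+x+i\tau$ with $0<x\le r_1$ and
\[
|\zeta(s_2)-a_j|\gg M^{-1}\max(1,|\zeta(s_1)|).
\]
Apply \eqref{eq:jensen} with center $s_2$, $R=6r_1$ and $\epsilon=1/2$. It shows that the range $|z|\le r_1$ contributes $O(\mu)$.

\medskip
\emph{The range $-3/2\le z\le-r_1$.} This concerns only $W$. Put $z=-x$. By the functional equation, \eqref{eq:stirling} and \eqref{eq:positive},
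\[
\frac d{dx}\log|\zeta(\tfrac12-x+i\tau)|=\Re\frac{\xi'}{\xi}(\tfrac12+x+i\tau)+\frac12\log T+O(1)\ge\frac13\log T .
\]
Similarly, \eqref{eq:logder} gives $\zeta'/\zeta\ll\mu\log T$ in this range.

On an interval where $|\zeta|\le|a_j|$ we have $\Re(1-\zeta/a_j)\ge0$, so $W_j=O(1)$. On an interval where $|\zeta|\ge|a_j|$ we have $\Re(1-a_j/\zeta)\ge0$, so $W_j$ is the increment of $\arg\zeta$ up to $O(1)$. Since $|\zeta|$ is monotone and $\sum c_j=0$, these increments cancel in $W$, except on the interval where $\min|a_j|\le|\zeta|\le\max|a_j|$. That interval has length $O(1/\log T)$. Hence this range contributes $O(\mu)$, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sector}]
Fix $p\ge2$. Apply Theorem \ref{thm:coupling} with
\[
A=B=8p+4,\qquad M=V,\qquad r=V^{-30B},\qquad U=V-60B\log V .
\]
Then $\Xi$ is independent of $Z$, and $\E|\Xi|^2\ll\log V$. For large $T$ we have $30B\log V\le H$ and $nH\le U$. So Proposition \ref{prop:model} applies to $f(w)=\log\zeta(\frac12+re^{-w}+i\tau)$. Almost surely,
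\begin{align*}
Q(f;[H,nH])&=W\big([\tfrac12+re^{-nH},\ \tfrac12+re^{-H}]\big),\\
C(f;[H,n(\theta)H])&=D\big([H-\log r,\ n(\theta)H-\log r]\big).
\end{align*}
By Lemma \ref{lem:crude} these variables have $L^{2p}$ norm $O(V^2)$, and by Proposition \ref{prop:model}(2) so do $Q^*$ and $C^*$. The exceptional event in Proposition \ref{prop:model}(1) has probability $O(V^{-4p})$. By H\"older's inequality the two variables differ from $Q^*$ and $C^*$ by $O(1)$ in $L^p$.

In each of $[-1,\sigma_0]$ and $(-\infty,\theta V]$ two intervals remain, and for them the measures in Lemma \ref{lem:crude} are $O(H)$. By that lemma and \eqref{eq:argument},
\[
\Big\|2\pi\sum_jc_jS_{a_j}(\tau)-Q^*\Big\|_p+\|C_a(\tau)-C^*\|_p\ll_pV^{1/20}H\ll V^{1/10}.
\]
Convergence in distribution, including the joint convergence for $\theta=1$, now follows from Proposition \ref{prop:model}(3). By Proposition \ref{prop:model}(2), the variables $V^{-1/4}\sum c_jS_{a_j}(\tau)$ and $V^{-1/2}C_a(\tau)$ are bounded in $L^p$. Since $p$ is arbitrary, all their moments converge.
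\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $a,b\neq1$ we have $N_a-N_b=S_a-S_b$. Take $(a_1,a_2)=(a,b)$ and $(c_1,c_2)=(1,-1)$ in Theorem \ref{thm:main}. Then
\[
|\varphi(\lambda)|^2=2-2\cos\big(\lambda_1\log|a/b|+\lambda_2\arg(a/b)\big),
\]
and the second moment of the limit is $\kappa\,\E\ell=\kappa\sqrt{2/\pi}=c(a/b)$. The last assertion holds because $\sqrt{\kappa\ell}\,\mathcal N$ is almost surely finite and nonzero.
\end{proof}

\end{document}
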